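\documentclass[notitlepage,10pt]{article}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{theorem}[remark]{THEOREM}
\newtheorem{proposition}[remark]{PROPOSITION}

\newcommand{\Mt}{\widetilde{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trd}{trd}

\begin{document}

\title{\bf O'Grady's Resolution as a Moduli Space,\\ and its Reduction at the Prime Two}
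\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two sporadic types of hyperk\"ahler varieties come from O'Grady's
symplectic resolution of the moduli space $M(2v)$ of semistable sheaves on a
K3 or abelian surface, where $v^2=2$. The known constructions of this
resolution proceed by blowing up and exclude characteristic two. We show that
the resolution is itself a moduli space. It parametrises the limits of the
sheaves $E\oplus E$, with $E$ stable, that have a four-dimensional
endomorphism algebra and are not doubles of strictly semistable sheaves. This
moduli space is smooth and projective over a regular base, with no restriction
on residue characteristics, and Mukai's $2$-form extends to it without
degenerating. It follows that O'Grady's tenfold has good reduction, also at
$2$, whenever the K3 surface has a smooth model with a generic polarisation,
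and that some tenfolds of this type over number fields have good reduction
everywhere. The sixfold behaves differently. If the abelian surface has
ordinary reduction at $2$, then the sixfold has no smooth proper model over
any finite extension, even if algebraic spaces and birational hyperk\"ahler
models are allowed. The construction rests on the degenerations of quaternion
algebras and uses neither formality nor a computation of rings of invariants.
\end{abstract}

\tableofcontents

\section{\label{sec1}Overview of the Main Results}

\begin{theorem}\label{main}
Let $T$ be a regular integral scheme of finite type over an excellent ring,
$S\to T$ a smooth projective family of K3 or abelian surfaces, $v$ a Mukai
vector with $v^2=2$, and $H$ a generic polarisation. In the stack of
semistable sheaves with Mukai vector $4v$, form the reduced closure of
$$\{\,E\oplus E\ :\ E\textrm{ stable with Mukai vector }2v\,\}.$$
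Let $\fQ$ consist of the geometric points $\cE$ of this closure such that
$\dim\End(\cE)=4$ and $\cE$ is not of the form $F\oplus F$ with $F$ strictly
semistable. Then $\fQ$ is open in the closure, and the following hold.
\begin{description}
\item[(a)] The \'etale sheaf of isomorphism classes of objects of $\fQ$ is
represented by a scheme $\Mt$, smooth and projective of relative dimension
$10$ over $T$. Its formation commutes with change to any other such base, in
particular with passage to geometric fibres.
\item[(b)] There is a surjective morphism $\Mt\to M(2v)$ which is an
isomorphism over the stable locus $M^s$. This locus is dense in every fibre of
$\Mt$, and Mukai's form on it extends to an everywhere nondegenerate relative
$2$-form $\sigma$ on $\Mt$.
\item[(c)] For $T=\Spec\mathbb{C}$, the morphism $\Mt\to M(2v)$ is O'Grady's
resolution.
\end{description}
\end{theorem}

The terminology is explained in \S\ref{sec2}. O'Grady \cite{OG1,OG2}
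constructed his resolution by two blow-ups and a contraction, and Lehn and
Sorger \cite{LS} identified it with the blow-up of the reduced singular locus.
For a K3 surface it is a hyperk\"ahler tenfold, of type OG10. For an abelian
surface its Albanese fibres are hyperk\"ahler sixfolds, of type OG6. These
types do not depend on $v$ \cite{PR}. Fu, Li and Zou \cite{FLZ} carried the
construction for abelian surfaces to odd characteristic, and Fu, Huang and Li
work with the tenfold for $p>11$ \cite[Example 2.13]{FHL}. It is pointed out
in \cite{FLZ} that two ingredients require $p\neq2$: a vanishing property of
the Kuranishi map, and the classical invariant theory of $\mathrm{SL}_2$.
A description of the points of the resolution by simple sheaves, valid outside
a subset of codimension three, was given in \cite[\S2.2]{OG2}.

The idea of replacing $E$ by $E\oplus E$ and letting $\End(E\oplus E)$
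degenerate is Seshadri's. He used it to desingularise moduli of rank two
bundles on a curve; see \cite{Ses} and Nori's appendix there. Venkata Balaji
\cite{VB1,VB2} treated the resulting algebras over general base schemes. Kiem
and Li \cite{KL} showed that Seshadri's variety is a blow-down of Kirwan's
desingularisation. On a surface the deformations of polystable sheaves are
obstructed, so the limits we want form only one component of the natural
parameter space. The main step below is to find equations for that component,
by dividing the obstruction by the discriminant of the endomorphism algebra.

At the prime $2$, Theorem \ref{main} leads to opposite conclusions for the two
examples.

\begin{theorem}\label{tenfold}\
\begin{description}
\item[(a)] Suppose that $S\to T$ is a family of K3 surfaces as above, that the
generic point of $T$ has characteristic zero, and that $M(v)$ is nonempty.
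Then $\Mt$ is a smooth projective model of O'Grady's tenfold. Every geometric
fibre, including those of characteristic $2$, is simply connected, carries a
closed nondegenerate $2$-form, and has the Betti numbers of type {\rm OG10}.
\item[(b)] There are a number field and a smooth projective scheme over its
full ring of integers whose generic fibre is of type {\rm OG10}.
\end{description}
\end{theorem}

\begin{theorem}\label{sixfold}
Let $\cO$ be a complete discrete valuation ring of characteristic zero, with
algebraically closed residue field $k$ of characteristic $p>0$ and fraction
field $K$. Let $S$ be an abelian scheme of relative dimension $2$ over $\cO$,
with $v$ and $H$ as above and $M(v)$ nonempty. Let $\cX_K$ be the associated
sixfold, an Albanese fibre of $\Mt_K$.
\begin{description}
\item[(a)] If $p\neq2$, the Albanese fibre through any $K$-point of $\Mt$ has
a smooth projective model over $\cO$.
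\item[(b)] Suppose that $p=2$ and that $S_k$ is ordinary. Then over no finite
extension of $\cO$ is there a smooth proper algebraic space whose generic
fibre is a projective hyperk\"ahler variety birational to $\cX_K$.
\end{description}
\end{theorem}

\begin{remark}\rm
Part (a) of Theorem \ref{sixfold} is essentially in \cite{FLZ} and is included
for comparison. In (b) the group $H^2(\cX_{\overline K},\mathbb{Q}_\ell)$ is
unramified, being a quotient of the cohomology of $\Mt_{\overline K}$. Over a
complex disc, finite monodromy on $H^2$ does give a smooth model after base
change and birational modification \cite{KLSV}. We do not treat the sixfolds
of non-ordinary surfaces at $2$. Nor do we compute the Hodge numbers of the
fibres of $\Mt$ in positive characteristic.
\end{remark}

Theorem \ref{main} is assembled from the next two results. The first says that
$\fQ$ selects exactly one limit for each degenerating family of stable
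sheaves.

\begin{theorem}\label{properness}
The locus $\fQ$ is open in the closure, and it is a gerbe over a projective
$T$-scheme $\Mt$. The line bundle $\det\End(\cE)$ descends to $\Mt$ and is
ample relative to $M(4v)$.
\end{theorem}

\begin{theorem}\label{smoothness}
The scheme $\Mt$ is smooth over $T$ of relative dimension $10$. A geometric
point $\cE$ of $\Mt\setminus M^s$ is of one of two kinds.
\begin{description}
\item[(II)] $\cE=F_1\oplus F_2$, where $F_1,F_2$ are nonsplit extensions, in
opposite orders, of two non-isomorphic stable sheaves with Mukai vector $v$.
These points have codimension $1$ in each fibre.
\item[(III)] $\cE$ has a single stable factor, repeated four times, and
$\End(\cE)$ is an exterior algebra on two generators. These points have
codimension $3$ in each fibre.
\end{description}
\end{theorem}

\noindent After the preparations of \S\ref{sec2}, we prove Theorem
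\ref{properness} in \S\ref{sec3}. Theorems \ref{smoothness}, \ref{main} and
\ref{tenfold} follow in \S\ref{sec4}, and Theorem \ref{sixfold} in
\S\ref{sec5}.

\section{\label{sec2}Notations and Preliminaries}

\paragraph{Sheaves and their Moduli.}
A Mukai vector is a triple $v=(r,L,s)$ with $r,s\in\mathbb{Z}$ and
$L\in\mathrm{Pic}(S)$, considered up to numerical equivalence on the fibres.
Its square is $L^2-2rs$. Stability means Gieseker $H$-stability on geometric
fibres. As in \cite{FLZ}, we call $H$ {\em generic} if on every geometric
fibre each strictly semistable sheaf with vector $2v$ has two stable factors,
both with vector $v$. All semistable sheaves with vector $v$ are then stable.

By Langer \cite{Lan}, the semistable sheaves with a given vector $w$ form a
stack of finite type over $T$. It maps to a projective $T$-scheme $M(w)$ whose
geometric points are the S-equivalence classes. By Mukai
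\cite[Theorem 1.17]{Muk}, the algebraic space $\Spl(w)$ of simple sheaves is
smooth over the relative Picard scheme. The components of that scheme which
concern us have sections and are smooth over $T$. So $\Spl(v)$ and $\Spl(2v)$
are smooth over $T$, of relative dimensions $4$ and $10$.

Mukai's form on these spaces is given by the Yoneda product
$\Ext^1(E,E)^{\otimes2}\to\Ext^2(E,E)$. It is perfect by Serre duality. It is
alternating in every characteristic, because $\xi\circ\xi$ is the obstruction
to extending the deformation $\xi$ to second order. Its values lie in a line
bundle from $T$, which we suppress by working locally on $T$.

\paragraph{Quaternion Rings.}
By a {\em quaternion ring} we mean a rank $4$ algebra bundle which is locally
the even Clifford algebra of a ternary quadratic form. Every schematic
specialisation of rank $4$ Azumaya algebras is of this kind (\cite{VB1};
\cite[Theorem 1.6(a)]{VB2}). This applies to any rank $4$ algebra bundle on a
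reduced scheme which is Azumaya on a dense open set. Over an algebraically
closed field $k$, of any characteristic, the ternary forms are $XY+Z^2$, $XY$,
$Z^2$ and $0$. They give the following algebras.
\begin{description}
\item[(I)] The matrix algebra $M_2(k)$.
\item[(II)] The algebra with basis $e_1,e_2,a,b$, where $e_1,e_2$ are
orthogonal idempotents, $a=e_2ae_1$, $b=e_1be_2$ and $ab=ba=0$.
\item[(III)] The exterior algebra, with basis $1,x,y,xy$.
\item[(IV)] The algebra $k\oplus J$, with $\dim J=3$ and $J^2=0$.
\end{description}
Let $\trd$ be the reduced trace of a quaternion ring $B$. The expression
$\trd([a,b]c)$ is alternating and vanishes when an argument is $1$. Hence,
after trivialising $\det B$,
$$\trd([a,b]c)=\Delta\cdot\det(1,a,b,c).$$
This defines the discriminant $\Delta$, a section of $(\det B)^{-1}$. It is
invertible exactly at the points of type (I).

\begin{lemma}\label{division}
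Let $B$ be a quaternion ring over a complete noetherian local ring, with
$\Delta$ a nonzerodivisor. If a convergent sum
$\sum u_\nu[a_\nu,b_\nu]w_\nu$ is zero in $B$, then
$\sum\det(1,a_\nu,b_\nu,w_\nu cu_\nu)=0$ for every $c\in B$.
\end{lemma}
\noindent{\bf Proof.} Multiply on the right by $c$ and apply $\trd$. Then use
$\trd(u[a,b]wc)=\trd([a,b]wcu)$ and cancel $\Delta$.
{\bf Q.E.D., Lemma \ref{division}.}

\paragraph{The Stack of Limits.}
The closure in Theorem \ref{main} is the schematic image of the morphism
$E\mapsto E\oplus E$, whose source is smooth over $T$. It therefore commutes
with flat base change. On it we have $\dim\End(\cE)\geq4$. Let $\fN$ be the
open substack where equality holds. As $\fN$ is reduced, $B=\End(\cE)$ is
locally free of rank $4$ and commutes with all base changes. It is a
quaternion ring.

The inertia of $\fN$ is the smooth group $B^\times$. So $\fN$ is a gerbe over
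a reduced quasi-separated algebraic space $N$ of finite type, which represents
the sheaf of isomorphism classes \cite[Tag 06QJ]{St}. The map $\fN\to N$ is
smooth, and hence has sections over strictly henselian local rings.

Where $B$ is Azumaya we have $\cE=F\oplus F$ \'etale locally, with $F$ simple.
The locus where moreover $F$ is stable is open and dense, and
$F\mapsto F\oplus F$ identifies $M^s$ with its image in $N$. We call the
remaining Azumaya points {\em spurious}. Thus $\fQ$ is the complement in $\fN$
of the locally closed set of spurious points.

\paragraph{The Algebra of a Set of Stable Sheaves.}
Let $(R,\fm_R)$ be a complete noetherian local ring over $T$ with
algebraically closed residue field $k$. Fix a finite set $\{E_i\}$ of pairwise
non-isomorphic stable sheaves on $S_k$ with the same reduced Hilbert
polynomial. The sheaves on $S_R$ having a finite filtration with quotients
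among the $E_i$ form an abelian category $\cC$. Its objects have finite
length, and its simple objects are the $E_i$.

By Gabriel \cite[Chap.\ IV]{Gab} there is an equivalence $\Phi$ from $\cC$ to
the discrete modules of finite length over a pseudocompact $R$-algebra
$\Lambda$, with every $\Phi(E_i)$ of dimension one over $k$. This is the
noncommutative deformation algebra of the $E_i$; compare \cite{Lau}. The
sheaves on $S_k$ correspond to the modules killed by $\fm_R$. So $\Lambda$ is
topologically generated over $R$ by idempotents $e_i$ and by lifts of bases of
the duals of the spaces $\Ext^1_{S_k}(E_i,E_j)$.

Let $A$ be a complete noetherian local $R$-algebra with residue field $k$. Let
$\cE$ be an $A$-flat coherent sheaf on $S_A$ with $\cE_k\in\cC$, and put
$\Phi(\cE)=\varprojlim\Phi(\cE/\fm_A^n\cE)$. Counting lengths shows that this
is a free $A$-module. By Grothendieck's existence theorem, $\Phi$ is an
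equivalence from such sheaves to the finite free $A$-modules with a continuous
$A$-linear action of $\Lambda$. It commutes with change of $A$.

We need just one relation in $\Lambda$. It takes the place of the vanishing
property of the Kuranishi map used in \cite{LS}.

\begin{lemma}\label{relation}\
\begin{description}
\item[(1)] Let the set consist of one sheaf $E$ with vector $v$. Any
generators $x_1,\dots,x_4$ as above satisfy a relation
\begin{equation}\label{rel}
\sum_{i<j}\omega_{ij}[x_i,x_j]+\sum_\nu c_\nu\,u_\nu[x_{i_\nu},x_{j_\nu}]w_\nu=0 .
\end{equation}
Here $(\omega_{ij})$ is an invertible alternating matrix over $R$, the $c_\nu$
lie in $R$, and $u_\nu,w_\nu$ are monomials whose total degree is positive and
tends to infinity with $\nu$.
\item[(2)] Let the set consist of two sheaves $E_1,E_2$ with vector $v$. The
generators are four loops at each vertex and arrows
$a_1,a_2\in e_2\Lambda e_1$, $b_1,b_2\in e_1\Lambda e_2$. They satisfy a
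relation $\sum\omega_{ij}b_ia_j+r'+r''=0$ in $e_1\Lambda e_1$. Here
$(\omega_{ij})\in\mathrm{GL}_2(R)$, the series $r'$ involves only paths of
length $\geq3$ through the vertex $2$, and $r''$ is a series in the loops at
the vertex $1$ with zero abelianisation.
\end{description}
\end{lemma}
\noindent{\bf Proof.} The numbers of generators follow from Riemann--Roch. In
(1), let $I$ be the kernel of
$R\langle\!\langle x_1,\dots,x_4\rangle\!\rangle\to\Lambda$ and put
$V=\Ext^1_{S_k}(E,E)$. Modulo $\fm_R$ the elements of $I$ have no terms of
degree $<2$. Let $I_2\subset V^*\otimes V^*$ be the space of their quadratic
terms.

Suppose that $\tau=(\tau_{ij})\in V\otimes V$ is orthogonal to $I_2$. Take a
$k$-vector space with basis $e,f_1,\dots,f_4,g$ and set $x_ie=f_i$,
$x_if_j=\tau_{ij}g$ and $x_ig=0$. This is a $\Lambda$-module. The existence of
the corresponding sheaf, with its three-step filtration, shows that the Yoneda
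product kills $\tau$. Hence the Yoneda form belongs to $I_2$. Choose $r\in I$
whose quadratic term modulo $\fm_R$ is this form.

The universal deformation of $E$ has base $R[[t_1,\dots,t_4]]$. It gives a
homomorphism $\Lambda\to R[[t_1,\dots,t_4]]$ taking the $x_i$ to a system of
coordinates. So $I$ lies in the closed ideal generated by the $[x_i,x_j]$, and
$r$ has the form (\ref{rel}).

In (2), apply the same argument to the Yoneda form
$\bigoplus_i\Ext^1(E_i,E_1)\otimes\Ext^1(E_1,E_i)\to\Ext^2(E_1,E_1)$. Its
summand for $i=2$ is perfect by Serre duality. The universal deformation of
$E_1$ gives the assertion about $r''$.
{\bf Q.E.D., Lemma \ref{relation}.}

\section{\label{sec3}Proof of Properness: Theorem \ref{properness}}

\begin{proposition}\label{limit}
Let $R$ be as above, and let $A$ be a complete discrete valuation ring which
is a local $R$-algebra with residue field $k$ and fraction field $K$. Let $E$
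be a stable sheaf on $S_K$ with vector $2v$.
\begin{description}
\item[(1)] Up to isomorphism, $E\oplus E$ has exactly one flat extension $\cE$
to $S_A$ such that $\cE_k$ is a point of $\fQ$.
\item[(2)] Suppose that $\cE_k\notin M^s$, and form $\Lambda$ from its stable
factors. Then $\Phi(\cE_k)$ is free of rank one over the image of $\Lambda$ in
$\End_k\Phi(\cE_k)$. This image has type {\rm(II)} if there are two distinct
factors, and type {\rm(III)} if there is one.
\end{description}
\end{proposition}

\paragraph{Proof of Prop.\ref{limit}.}
By Langton's theorem \cite[Theorem 2.B.1]{HL}, $E$ extends to a flat sheaf
$\cF$ with $\cF_k$ semistable. Form $\Lambda$ from the stable factors of
$\cF_k$ and put $W=\Phi(\cF)$. Since $M(4v)$ is separated, every semistable
limit of $E\oplus E$ lies in $\cC$. The flat extensions of $E\oplus E$ with
semistable special fibre therefore correspond to the $\Lambda$-stable lattices
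in $W_K\oplus W_K$. If $\cF_k$ is stable, then $W$ has rank one, all these
lattices are isomorphic, and $\cE=\cF\oplus\cF$.

Suppose now that $W$ has rank two. An invariant line in $W_K$, over any finite
extension of $K$, would give a subsheaf of $E$ with vector $v$. So $W_K$ is
absolutely irreducible. By Burnside's theorem the image $D$ of
$\Lambda\otimes_RA$ in $\End_A(W)$ is an order in $M_2(K)$, and hence a
quaternion ring with $\Delta\neq0$. Its reduction $D_k$ is a quotient of
$\Lambda$ whose simple modules are the $\Phi(E_i)$. Thus $D_k$ has type (II)
if there are two distinct factors, and type (III) or (IV) otherwise.

We exclude type (IV). Apply Lemma \ref{division} to (\ref{rel}), reduce modulo
$\fm_A$, and take $c\in J$. Every product $w_\nu cu_\nu$ vanishes because
$J^2=0$. We obtain
$$\Big(\sum_{i<j}\omega_{ij}\,x_i\wedge x_j\Big)\wedge c=0
\quad\textrm{in }\textstyle\bigwedge^3J,\qquad\textrm{for all }c\in J .$$
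So the bivector $\omega$ has image zero in $\bigwedge^2J$. But the $x_i$ span
$J$, and a nondegenerate bivector on a space of dimension four has nonzero
image in every quotient of dimension three. This is a contradiction.

It remains to decide which lattices $L\subset W_K\oplus W_K$ satisfy
$\dim\End_{D_k}(L_k)=4$.

In type (II) the indecomposable modules are the two simple modules $L_1,L_2$
and their projective covers $P_1,P_2$, which have length two. Each simple
module occurs twice in $L_k$. The modules $P_i\oplus L_1\oplus L_2$ and
$L_1^2\oplus L_2^2$ have endomorphism algebras of dimensions $5$ and $8$. The
modules $P_i\oplus P_i$ give spurious points. Only the free module
$P_1\oplus P_2$ is left.

In type (III) the algebra is local and self-injective. So a module of
dimension four with simple top or simple socle is free. Any other module of
dimension four has at least four independent homomorphisms from its top to its
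socle. Together with the identity these give $\dim\End\geq5$, unless the
module is semisimple, in which case $\dim\End=16$.

In both cases, then, a point of $\fQ$ can arise only if $L_k\cong D_k$. By
Nakayama's lemma this means $L\cong D$. Conversely, $D$ is a lattice in
$W_K\oplus W_K$. The corresponding limit has endomorphism algebra
$D_k^{\rm op}$, so it is a point of $\fQ$.
{\bf Q.E.D., Prop.\ref{limit}.}

\paragraph{The Family over a Complete Local Ring.}
Let $z$ be a point of $\fQ$ outside $M^s$, with values in an algebraically
closed field $k$, lying over $t\in T$. Choose a complete regular local ring
$R$, flat over $\cO_{T,t}$, with $\fm_R=\fm_tR$ and residue field $k$. Let $A$
be the completed local ring of $N_R$ at $z$, and let $\cE$ be a family over
$A$ lifting $\Spec A\to N$.

The open set $M^s_R$ is dense in the reduced space $N_R$ and smooth over $R$.
So $\Delta$ is a nonzerodivisor in $A$, and the dimension formula gives
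\begin{equation}\label{dim}
\dim A=\dim R+10 .
\end{equation}
Choose a prime of $A$ of dimension one lying over $M^s$. Normalise the
quotient, and make a finite extension so that the generic fibre has the form
$E\oplus E$. By Prop.\ref{limit}(2), the module $\Phi(\cE_k)$ is free of rank
one over the image of $\Lambda$. It is therefore also free of rank one over
its endomorphism algebra $B_k$. Two applications of Nakayama's lemma give:
\begin{equation}\label{free}
\Phi(\cE)\textrm{ is free of rank one over }B,\ \textrm{ and }\
\Lambda\otimes_RA\longrightarrow D:=\End_B\Phi(\cE)\cong B^{\rm op}
\ \textrm{ is surjective.}
\end{equation}
In particular $\Phi(\cE)\cong D$ as a $\Lambda$-module.

\paragraph{Proof of Openness and Properness.}
Suppose that $z$ lies in the closure of the spurious locus. As above we find a
discrete valuation ring over $A$, with residue field $k$, whose generic point
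is spurious. After a finite extension, the generic fibre of $\cE$ has a
subsheaf with vector $v$. Its saturation is a flat subsheaf whose special
fibre is one of the stable factors of $\cE_k$. So it gives a
$\Lambda$-submodule of rank one. This is impossible: by (\ref{free}), the
algebra $\Lambda$ generates an Azumaya algebra of rank four at the generic
point. Hence the spurious locus is closed and $\fQ$ is open. Let
$\Mt\subset N$ be the corresponding open subspace.

As $M^s$ is dense in $\Mt$, the valuative criteria need only be checked for
discrete valuation rings whose generic point maps to $M^s$. These rings may be
extended, so we may take them complete with algebraically closed residue field.
Their points of $\Mt$ then lift to $\fQ$. Existence and uniqueness now follow
from Prop.\ref{limit}(1) with $R=A$. Thus $\Mt$ is proper over $T$.

\paragraph{Proof of Projectivity.}
Inner automorphisms of $B$ have determinant one on the Azumaya locus, and
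hence everywhere. So $\det B$ descends to $\Mt$. The morphism $\Mt\to M(4v)$
is proper, so it suffices to prove that $\det B$ is ample on each reduced
geometric fibre $Z$. A fibre meeting $M^s$ is a point.

For any other fibre take $R=k$, and form $\Lambda$ from the stable factors
common to the points of $Z$. Let $\Lambda_4$ be the quotient of $\Lambda$ by
the fourth power of its radical. It has finite dimension, so
$\Lambda_4=\Phi(\mathcal{P})$ for some $\mathcal{P}\in\cC$. On objects of
length at most four we have $\Phi=\Hom(\mathcal{P},-)$.

For a family $\cE$ on an \'etale chart of $Z$, the spaces
$\Hom(\mathcal{P},\cE_z)$ all have dimension four. They therefore form a
vector bundle, with commuting actions of $\Lambda_4$ and $B$. By (\ref{free})
this bundle is locally free of rank one over $B$, and $\Lambda_4\otimes\cO$
maps onto its algebra $D$ of $B$-linear endomorphisms. The kernel depends only
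on the isomorphism class of $\cE$, and it determines that class. We obtain an
injective, hence finite, morphism from $Z$ to the Grassmannian of
four-dimensional quotients of $\Lambda_4$. So $\det D$ is ample.

The local isomorphisms $D\cong B^{\rm op}$ given by generators of the module
differ by inner automorphisms. Hence $\det D\cong\det B$.
{\bf Q.E.D., Theorem \ref{properness}.}

\section{\label{sec4}Proof of Smoothness: Theorems \ref{smoothness}, \ref{main} \& \ref{tenfold}}

We keep the notations $z,R,A,\cE,D$ of (\ref{dim}) and (\ref{free}). The
division of points into types (II) and (III) is Prop.\ref{limit}(2). To prove
smoothness we show that $A$ is a quotient of a power series ring in ten
variables over $R$. By (\ref{dim}) it is then equal to that ring.

Suppose that certain elements of $\fm_A$ determine the $\Lambda$-module $D$,
in the sense that the matrices of the generators of $\Lambda$ are polynomials
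in them. Then they generate $\fm_A/\fm_RA$. Indeed, a tangent vector
$A\to k[\varepsilon]$ which kills these elements and $\fm_R$ gives the trivial
deformation of $\Phi(\cE_k)$. It therefore gives the trivial deformation of
$\cE_k$, and so is zero.

\paragraph{Proof of Theorem \ref{smoothness} at Points of Type (II).}
Choose the arrows in Lemma \ref{relation}(2) so that $a_2$ and $b_2$ vanish in
$D_k$. Let $a,b\in D$ be the images of $a_1,b_1$. Then $e_1,e_2,a,b$ is a
basis of $D$, and
$$ba=\delta e_1,\qquad ab=\delta e_2,\qquad a_2\mapsto\alpha a,\qquad
b_2\mapsto\beta b$$
with $\alpha,\beta,\delta\in\fm_A$. The eight loops act at their vertices by
scalars $\lambda_1,\dots,\lambda_8\in\fm_A$. These eleven elements determine
the module. Moreover $\Delta=\pm\delta$, so $\delta$ is a nonzerodivisor.

Evaluate the relation of Lemma \ref{relation}(2) in the commutative ring
$e_1De_1=A$. The term $r''$ vanishes. Each path in $r'$ contains a loop or
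makes at least two excursions to the vertex $2$. After cancelling $\delta$ we
get
$$\omega_{11}+\omega_{12}\alpha+\omega_{21}\beta+\omega_{22}\alpha\beta+\rho=0,$$
where $\rho$ is a power series in the ideal
$(\lambda_1,\dots,\lambda_8,\delta)$. It follows that $\omega_{11}\in\fm_R$.
Since $(\omega_{ij})$ is invertible, $\omega_{21}$ is a unit. So $\beta$ can be
eliminated, and
\begin{equation}\label{typeII}
A=R[[\lambda_1,\dots,\lambda_8,\alpha,\delta]].
\end{equation}
The points of type (II) form the divisor $\delta=0$.

\paragraph{Proof of Theorem \ref{smoothness} at Points of Type (III).}
Choose the generators in Lemma \ref{relation}(1) so that $x_3$ and $x_4$
vanish in $D_k$. Let $x,y\in D$ be the images of $x_1,x_2$. Then $1,x,y,xy$ is
a basis of $D$, and we normalise $\det(1,x,y,xy)=1$. The quadratic identity of
a quaternion ring and its polarisation give
$$x^2=p_1x+p_2,\qquad y^2=p_3y+p_4,\qquad xy+yx=p_3x+p_1y+p_5$$
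with $p_i\in\fm_A$. The five $p_i$ and the eight coordinates of the images of
$x_3,x_4$ determine the module. So $A$ is a quotient of a power series ring
over $R$ in these thirteen variables. By Lemma \ref{division}, the three
series
$$\Theta(c)=\sum_{i<j}\omega_{ij}\det(1,x_i,x_j,c)
+\sum_\nu c_\nu\det(1,x_{i_\nu},x_{j_\nu},w_\nu cu_\nu),\qquad c=xy,\ y,\ x,$$
vanish in $A$.

At the closed point $\Theta(xy)$ reduces to $\omega_{12}$, so
$\omega_{12}\in\fm_R$. As the Pfaffian of $\omega$ is a unit, so is
$\omega_{13}\omega_{24}-\omega_{14}\omega_{23}$. After a linear change of
$x_3,x_4$ we may assume that
$$\omega_{13}\equiv\omega_{24}\equiv1,\qquad
\omega_{14}\equiv\omega_{23}\equiv0\pmod{\fm_R}.$$

We now differentiate in three of the thirteen directions. Work over
$k[\varepsilon]$, keep all the $p_i$ equal to zero, and put
$$x_3=\varepsilon(\alpha y+\beta xy),\qquad x_4=\varepsilon\gamma\,xy .$$
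For $c=xy$ every product $w_\nu cu_\nu$ is zero, and we find
$\Theta(xy)=\varepsilon\alpha$.

Next let $\alpha=0$, and let $c$ be $x$ or $y$. Each $w_\nu cu_\nu$ is a
multiple of $xy$. It is zero if $u_\nu$ or $w_\nu$ involves $x_3$ or $x_4$. If
instead $x_{i_\nu}$ or $x_{j_\nu}$ is $x_3$ or $x_4$, then two arguments of
the determinant are multiples of $xy$. So the second sum does not depend on
$\beta$ or $\gamma$. As $\Theta(c)$ vanishes at the closed point, the first sum
gives
$$\Theta(y)=\det(1,x,\varepsilon\beta xy,y)=-\varepsilon\beta,\qquad
\Theta(x)=\det(1,y,\varepsilon\gamma xy,x)=\varepsilon\gamma .$$
The Jacobian matrix with respect to $\alpha,\beta,\gamma$ is thus triangular
with diagonal entries $\pm1$. It is invertible in every characteristic, so
these three variables can be eliminated. Hence $A$ is the power series ring in
the remaining ten, which include $p_1,\dots,p_5$.

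Finally, the algebra with structure constants $p_i$ is geometrically local
exactly when $x-\lambda$ and $y-\mu$ generate an exterior algebra for some
scalars $\lambda,\mu$. This says that
$(p_1,\dots,p_5)=(2\lambda,-\lambda^2,2\mu,-\mu^2,-2\lambda\mu)$. These points
form a surface in $\mathbb{A}^5$, so type (III) has codimension three.
{\bf Q.E.D., Theorem \ref{smoothness}.}

\paragraph{Proof of Theorem \ref{main}.}
Theorems \ref{properness} and \ref{smoothness} give (a), apart from base
change. They also show that $M^s$ is dense in every fibre. Hence for a regular
$T'$ the stack $\fQ\times_TT'$ is reduced, and the doubles of stable sheaves
are dense in it. So it is contained in the stack $\fQ$ formed over $T'$. The
opposite inclusion is clear from the definition.

For (b), consider the closure of the diagonal copy of $M^s$ in
$\Mt\times_TM(2v)$. It lies in the fibre product over $M(4v)$, and the
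doubling map $M(2v)\to M(4v)$ is injective on geometric points. So this
closure is finite and birational over the normal scheme $\Mt$. It is therefore
the graph of a morphism, which is an isomorphism over $M^s$.

To see that this morphism is surjective, work in a geometric fibre. The
strictly semistable simple sheaves are the nonsplit extensions of two distinct
stable sheaves. They form a subset of dimension $9$ in the smooth tenfold
$\Spl(2v)$, so they are limits of stable sheaves. Their classes are dense in
the strictly semistable locus of $M(2v)$.

On an \'etale neighbourhood of a point of type (II) the idempotents of $B$
lift. So $\cE=\cF_1\oplus\cF_2$, where $\Phi(\cF_1)\cong De_1$ over $A$. The
sheaf $\cF_1$ is simple near that point. It defines a morphism to $\Spl(2v)$
which is the natural one over $M^s$. The coordinates
$\lambda_i,\alpha,\delta$ of (\ref{typeII}) are isomorphism invariants of the
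module $De_1$. So this morphism is injective on the tangent space of the
fibre, and hence \'etale. Mukai's form therefore extends nondegenerately
across the points of type (II). The remaining points have codimension three in
the regular scheme $\Mt$. The form extends across them, and its Pfaffian
cannot vanish in codimension greater than one. This proves (b).

Over $\mathbb{C}$, O'Grady's resolution is the blow-up of the reduced singular
locus, and its exceptional divisor is irreducible \cite{LS}. Both it and $\Mt$
are crepant resolutions of $M(2v)$, so they are isomorphic in codimension one.
On each of them a negative multiple of the exceptional divisor is relatively
ample. For $\Mt$ this follows from Theorem \ref{properness}, because
$\det B=\cO(-\mathrm{div}\,\Delta)$. Hence the two resolutions are isomorphic.
{\bf Q.E.D., Theorem \ref{main}.}

\paragraph{Proof of Theorem \ref{tenfold}.}
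In (a) the geometric generic fibre is of type OG10 by Theorem \ref{main}(c).
The form $\sigma$ is closed on that fibre, and hence everywhere. The other
assertions follow from the specialisation theorems for the fundamental group
and for $\ell$-adic cohomology.

For (b), take quartic surfaces with $H=\cO(1)$ and $v=(1,0,-1)$. A stable
factor of a strictly semistable sheaf with vector $2v$ has vector $(1,\xi,-1)$
with $\xi\cdot H=0$. Its square $\xi^2+2$ is at least $-2$. By the Hodge index
theorem, $H$ is thus generic unless some class $\xi\in H^\perp$ has
$\xi^2\in\{-2,-4\}$. Such classes are parametrised by a part of the relative
Picard scheme which is proper over the base. So the smooth quartics without
such a class form an open subscheme $U\subset\mathbb{A}^{35}_{\mathbb{Z}}$.

The geometric generic quartic has Picard number one in every characteristic
\cite{Del}. Hence $U\to\Spec\mathbb{Z}$ is surjective. Rumely's theorem
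\cite{Rum,MB} states that an irreducible separated scheme of finite type which
is surjective over $\mathbb{Z}$, with geometrically irreducible generic fibre,
has a point over the ring of integers of some number field. Apply Theorem
\ref{main} to the quartic given by such a point of $U$.
{\bf Q.E.D., Theorem \ref{tenfold}.}

\section{\label{sec5}Proof of Bad Reduction: Theorem \ref{sixfold}}

\paragraph{The Albanese Fibre and the Proof of (a).}
The abelian scheme $G=S\times S^\vee$ acts on $M(v)$ and on $\Mt$, by
translation and by tensor product. The Albanese morphisms of the generic
fibres extend over $\cO$ by the N\'eron property. Since $v^2=2$, they may be
normalised as morphisms to $G$ so that the one for $M(v)$ is an equivariant
isomorphism, while the one for $\Mt$ satisfies
$$a(g\cdot m)=a(m)+2g .$$
These are formulas of Mukai and Yoshioka; see \cite{Yos,MW}. Put
$\cX=a^{-1}(0)$. The action map $\cX\times G\to\Mt$ is the base change of
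multiplication by $2$ on $G$. So $a$ is flat, and $\cX$ is a flat projective
local complete intersection of relative dimension $6$. If $p\neq2$ the action
map is \'etale, so $\cX$ is smooth. This proves (a).

From now on $p=2$ and $S_k$ is ordinary. We write $X=\cX_k$, and $\pi$ for a
uniformiser. All Albanese fibres become isomorphic over $\overline K$, so it is
enough to treat $\cX$. We use two facts about the sixfold $\cX_{\overline K}$.
\begin{description}
\item[(i)] The group $G[2]$ acts trivially on its $H^2$, and every nontrivial
element has a fixed locus of dimension at most $2$ \cite{MW}.
\item[(ii)] Its Euler characteristic is $1920$ \cite{Rap}.
\end{description}

\paragraph{The Singular Locus of $X$.}
An orbit map $G\to M(v)$ pulls Mukai's form back to a nondegenerate invariant
$2$-form $\eta$ on $G$. For $\xi\in\Lie G$ let $\theta_\xi$ be the induced
vector field on $\Mt$. We claim that
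\begin{equation}\label{moment}
\iota_{\theta_\xi}\sigma=a^*(\iota_\xi\eta).
\end{equation}
By flatness it suffices to check this over $\overline K$. There the left side
is $a^*\lambda$ for some invariant $1$-form $\lambda$. Pull back along the
orbit map of a point of type (II). At such a point $\sigma$ is Mukai's form
for an extension of two sheaves with vector $v$. By additivity of the trace,
$\sigma$ pulls back to $2\eta$. The map $a$ becomes multiplication by $2$, up
to a translation. Hence $2\iota_\xi\eta=2\lambda$, which proves the claim.

By (\ref{moment}), the kernel of the cotangent map of $a$ at a point is
identified with the Lie algebra of its stabiliser. Since $G[2]^0\cong\mu_2^4$,
a point of $X$ is singular exactly when it is fixed by one of the fifteen
subgroups $\mu_2$. The fixed scheme of $\mu_2$ in $\Mt$ is smooth and proper
over $\cO$, because $\mu_2$ is linearly reductive. It is stable under $G$, and
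by (i) it has relative dimension at most $6$. Therefore
$$\dim\mathrm{Sing}\,X\leq2 .$$
In particular $X$ is normal. It is connected, and hence integral.

Suppose now that (b) fails. After extending $\cO$, let $\cY$ be a smooth
proper algebraic space as in the statement, and put $Y=\cY_k$. Birational
hyperk\"ahler manifolds are diffeomorphic \cite{Huy}, so $\cY_{\overline K}$
and $\cX_{\overline K}$ have the same Betti numbers. We shall construct a
nowhere vanishing vector field on $Y$.

\paragraph{Step 1: $X$ and $Y$ are Birational.}
This is a variant of the theorem of Matsusaka and Mumford \cite{MM}. Let
$\cO_x$ and $\cO_y$ be the local rings of $\cX$ and $\cY$ at the generic
points of $X$ and $Y$. They are discrete valuation rings with the same
fraction field and with uniformiser $\pi$. Properness gives morphisms
$\Spec\cO_x\to\cY$ and $\Spec\cO_y\to\cX$.

The special fibres are integral, so $\cX^{\rm sm}$ and $\cY$ carry nowhere
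vanishing relative $6$-forms $\omega_\cX$ and $\omega_\cY$. Write
$\omega_\cX=c\,\omega_\cY$ with $c\in K^\times$. The first morphism shows that
$c^{-1}\in\cO$. We prove that $c\in\cO$, that is, that $\omega_\cX$ is regular
on $\Spec\cO_y$.

The restriction of $\sigma$ is regular on $\cY_K$ and on $\Spec\cO_y$, and so
on all of $\cY$. It is nonzero on $X^{\rm sm}$, because a symplectic space of
dimension $10$ has no isotropic subspace of dimension $6$. Pulling back to
$\cO_x$, we see that it is not divisible by $\pi$ on $\cY$. Hence it is
nonzero on $Y$. It follows that the centre $Z\subset X$ of $\cO_y$ has
dimension at least $2$. If $Z$ meets $X^{\rm sm}$, then $\omega_\cX$ is
regular on $\Spec\cO_y$. So assume that $Z$ is a surface in
$\mathrm{Sing}\,X$.

Then $Z$ is fixed by a subgroup $\mu_2$, and $G\cdot Z$ is a component of
dimension $6$ of its fixed locus. No second subgroup $\mu_2$ fixes $Z$.
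Otherwise $\mu_2^2$ would act on the normal spaces of $G\cdot Z$, and none of
its three subgroups $\mu_2$ would have invariants there. But each character of
$\mu_2^2$ is trivial on one of these subgroups. So at a general point $z\in Z$
the Lie algebra of the stabiliser is a line $k\xi$.

Choose coordinates $t_1,\dots,t_4$ along the zero section of $G$ such that
$dt_1=\iota_\xi\eta$ at the origin of $G_k$. Near $z$ the equations
$a^*t_2=a^*t_3=a^*t_4=0$ define a smooth scheme $\cW$ of relative dimension
$7$. In it $\cX$ is the hypersurface $f=a^*t_1=0$. By (\ref{moment}), the form
$df$ on $\cW_k$ is a unit multiple of $\iota_{\theta_\xi}\sigma$.

Let $V_1\subset T_z\Mt_k$ be the nontrivial weight space of $\mu_2$. It has
dimension four, it is tangent to $\cW_k$, and $\sigma$ is nondegenerate on it.
The derivative of $\theta_\xi$ at $z$ acts on $V_1$ by a nonzero scalar. So
the Hessian of $f$ is nondegenerate on $V_1$.

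Choose \'etale coordinates $z_1,\dots,z_4,w_1,w_2,w_3$ on $\cW$ such that the
$\partial/\partial z_i$ span $V_1$ at $z$, and put
$u_i=\partial f/\partial z_i$. Then $u_1,\dots,u_4,w_1,w_2,w_3$ are also
\'etale coordinates near $z$. Choose $i$ so that the valuation $m$ of $u_i$ in
$\cO_y$ is least. Up to a unit we have
$$\omega_\cX=u_i^{-1}\,\Big(\bigwedge_{j\neq i}dz_j\Big)\wedge
dw_1\wedge dw_2\wedge dw_3 .$$
In $\Omega^1_{\cO_y/\cO}$ every $du_j$ is divisible by $\pi^m$. Hence so is
every $dz_j$, modulo the $dw_l$. Thus $\omega_\cX$ is divisible by $\pi^{2m}$,
and in particular it is regular.

So $c$ is a unit, and $\omega_\cY$ pulls back to a nonzero $6$-form on $X$.
Therefore $\Spec\cO_x\to\cY$ sends the closed point to the generic point of
$Y$, and $\cO_x=\cO_y$. The resulting birational map
$X^{\rm sm}\dashrightarrow Y$ is defined on an open set $V$ whose complement
has codimension at least two. It preserves the volume forms up to a scalar. So
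it is \'etale on $V$, and hence is an open immersion $V\hookrightarrow Y$.

\paragraph{Step 2: $Y\setminus V$ has Codimension at least Two.}
We use cohomology with coefficients in $\mathbb{Q}_\ell$, for $\ell$ odd. Put
$b=b_2(\cX_{\overline K})=b_2(Y)$. Since
$\Mt_{\overline K}=(\cX_{\overline K}\times G_{\overline K})/G[2]$, fact (i)
shows that $H^2(\Mt_{\overline K})\to H^2(\cX_{\overline K})$ is surjective.
Let $h$ be a very ample class on $\Mt$. By the hard Lefschetz theorem, the
form
$$(\alpha,\beta)\longmapsto\int\alpha\cdot\beta\cdot h^4\cdot a^*[0]$$
on $H^2(\Mt_{\overline K})=H^2(\Mt_k)$ has rank $b$. On the special fibre it
is computed on the surface cut out of $X$ by four general hyperplanes, and
this surface lies in $X^{\rm sm}$. Also $H^2(X^{\rm sm})\to H^2(V)$ is
injective, by purity. So the image of $H^2(\Mt_k)$ in $H^2(V)$ has dimension
at least $b$.

Every class in this image extends to $Y$. To see this, use as a correspondence
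the closure in $Y\times\Mt_k$ of the graph of $V\to\Mt_k$. Consequently
$H^2(Y)\to H^2(V)$ has rank $b$, and so is injective. A prime divisor on $Y$
has nonzero class, as one sees by pulling it back to a projective modification
of $Y$. Hence no prime divisor lies in $Y\setminus V$.

\paragraph{Step 3: A Vector Field without Zeros.}
The infinitesimal group $\Gamma=G_k[2]^0$ acts on $X$, and therefore on $V$.
Fix $0\neq\xi\in\Lie\Gamma=\Lie G_k$. By Step 2, the vector field
$\theta_\xi|_V$ extends to a vector field $\theta$ on $Y$. We show that
$\theta$ vanishes nowhere.

Let $U\to Y$ be \'etale with $U$ affine, and let $U'$ be the preimage of $V$.
The action of $\Gamma$ lifts to $U'$. It extends to $U$, because $U$ and $U'$
have the same regular functions. Put
$$P=(U\times G_k)/\Gamma,\qquad P'=(U'\times G_k)/\Gamma,$$
for the free action $\gamma(u,g)=(\gamma u,g-\gamma)$. The projection
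$P\to G_k/\Gamma$ is smooth, since it becomes $U\times G_k\to G_k$ after a
faithfully flat base change. Multiplication by $2$ induces an \'etale isogeny
$G_k/\Gamma\to G_k$. So the composite $q:P\to G_k$ is smooth.

The map $(u,g)\mapsto g\cdot u$ induces a $G_k$-equivariant morphism
$P'\to\Mt_k$, whose composite with $a$ is $q$. The pullback of $\sigma$
extends to a $2$-form $\tau$ on the smooth variety $P$, since $P\setminus P'$
has codimension at least two. Let $\theta'$ be the vector field induced by
$\xi$ on $P$. By (\ref{moment}) and the density of $P'$,
$$\iota_{\theta'}\tau=q^*(\iota_\xi\eta).$$
The right side vanishes nowhere, because $q$ is smooth. So $\theta'$ vanishes
nowhere. The map $U\to P$, $u\mapsto(u,0)$, is $\Gamma$-equivariant and
therefore carries $\theta$ to $\theta'$. Hence $\theta$ has no zero on $U$.

Contraction with $\theta$ now gives an exact complex
$0\to\Omega^6_Y\to\dots\to\Omega^1_Y\to\cO_Y\to0$. Therefore
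$\sum(-1)^i\chi(Y,\Omega^i_Y)=0$. This sum is constant in the smooth proper
family $\cY$. On the generic fibre it is the topological Euler characteristic,
which is $1920$ by (ii). This contradiction proves (b).
{\bf Q.E.D., Theorem \ref{sixfold}.}

\end{document}
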